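\documentclass[11pt]{amsart}

\title{Minimal non-hyperfinite actions of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1.4in]{geometry}
\usepackage{palatino, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]

\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ud}{\,\mathrm{d}}


\begin{document}

\begin{abstract}
We show that there is a minimal non-hyperfinite countable Borel equivalence relation. That is, $E_0$ has a countable immediate successor under Borel reducibility. It can be taken to be treeable. The examples are Bernoulli shifts of non-elementary hyperbolic groups, restricted to a conull set in which every null Borel set is hyperfinite. We obtain continuum many pairwise incomparable successors in this way. We then show that every countable non-amenable group has a free Borel action which generates a successor of $E_0$.
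\end{abstract}

\maketitle

\section{Introduction}

A Borel action of a countable group $\Gamma$ on a standard Borel space $X$ determines an orbit equivalence relation $E_\Gamma$, and every countable Borel equivalence relation is of this form. Given equivalence relations $F$ on $Y$ and $E$ on $X$, we say that $F$ is {\it Borel reducible} to $E$, and write $F \leq_B E$, if there is a Borel map $f \colon Y \to X$ such that $y F y'$ exactly when $f(y) E f(y')$. We write $F \sim_B E$ when there are reductions in both directions. A Borel equivalence relation is {\it hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. For a countable $E$ this means that $E \leq_B E_0$, where $E_0$ is eventual equality of binary sequences \cite{DJK}.

In the presence of an invariant probability measure, hyperfiniteness marks the boundary between amenable and non-amenable groups. Actions of amenable groups are hyperfinite on a conull set (see \cite{OW}, \cite{CFW}). Free actions of non-amenable groups never are. Moreover, Epstein \cite{Eps}, building on Ioana \cite{Ioa} and Gaboriau and Lyons \cite{GL}, showed that every non-amenable group has continuum many orbit inequivalent free ergodic actions.

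Under Borel reducibility, the amenable side of this boundary is again very simple. By the theorem of Harrington, Kechris and Louveau \cite{HKL}, every Borel equivalence relation is either reducible to equality on the reals or lies above $E_0$. The other side is again very large. Adams and Kechris \cite{AK} found continuum many incomparable countable Borel equivalence relations, and Hjorth \cite{Hjo} found such a family among the treeable ones.

These results leave open what happens immediately above $E_0$. Call a Borel equivalence relation $E$ a {\it successor of $E_0$} if $E \not\leq_B E_0$ and, for every Borel equivalence relation $F$,
\[ F \leq_B E \quad \implies \quad F \leq_B E_0 \ \hbox{ or } \ F \sim_B E. \]
The relations $E_1$ and $E_3$ are successors of $E_0$, by the dichotomy theorems of Kechris and Louveau \cite{KL} and of Hjorth and Kechris \cite{HK}. Neither is reducible to a countable relation. It is a long-standing question whether $E_0$ has a countable successor, that is, whether there is a minimal non-hyperfinite countable Borel equivalence relation (see \cite{CM}, \cite{Kec}). Conley and Miller \cite{CM} studied this question for the weaker notion of measure reducibility. They proved that the relations strictly above $E_0$ have no countable basis, and left the existence of a successor open in that setting as well.

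Our main result answers the question. By a {\it Bernoulli shift} we mean the shift action of $\Gamma$ on $(K, \kappa)^\Gamma$, where $(K, \kappa)$ is a standard probability space and $\kappa$ is not a point mass.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary hyperbolic group and let $\Gamma \actson (X, \mu)$ be a Bernoulli shift. Then there is an invariant conull Borel set $X_0 \subset X$ such that $E = E_\Gamma | X_0$ has the following properties:
\begin{enumerate}
\item \label{m:null} for a Borel set $A \subset X_0$, the relation $E|A$ is hyperfinite if and only if $\mu(A) = 0$;
\item \label{m:succ} $E$ is a successor of $E_0$.
\end{enumerate}
\end{theorem}

Taking $\Gamma = \F_2$ gives a treeable successor. One cannot take $X_0$ to be the whole free part of $X$, since this carries many other invariant measures. Property \eqref{m:null} says that the Borel structure of $E$ remembers the measure class of $\mu$. Results on orbit equivalence can therefore be applied directly to Borel reducibility, and we get the following.

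\begin{cor}\label{many}
There are continuum many pairwise incomparable countable successors of $E_0$. Furthermore, there are countable Borel equivalence relations $E'$ and $E''$ such that the intervals $[E_0, E']$ and $[E_0, E'']$, taken in the order of all Borel equivalence relations modulo $\sim_B$, are isomorphic to the ordinal $\omega + 1$ and to the power set of $\N$, respectively.
\end{cor}

In particular, every basis for the non-hyperfinite countable Borel equivalence relations under $\leq_B$ has the cardinality of the continuum.

The method also applies to arbitrary non-amenable groups. Recall that $F$ is {\it measure reducible} to $E$, written $F \leq_M E$, if every Borel probability measure on the space of $F$ has a conull Borel set $Y_0$ with $F|Y_0 \leq_B E$.

\begin{theorem}\label{general}
Let $\Gamma$ be a countable non-amenable group. Then the following hold:
\begin{enumerate}
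\item \label{g:borel} $\Gamma$ has a free Borel action whose orbit equivalence relation is a treeable successor of $E_0$;
\item \label{g:measure} every Bernoulli shift of $\Gamma$ has an invariant conull Borel set $X_0$ such that $E = E_\Gamma|X_0$ is a successor of $E_0$ under measure reducibility. That is, $E \not\leq_M E_0$, and every countable Borel equivalence relation $F \leq_M E$ satisfies $F \leq_M E_0$ or $E \leq_M F$.
\end{enumerate}
\end{theorem}

The action in \eqref{g:borel} need not preserve a probability measure. We do not know whether Theorem \ref{main} holds for every non-amenable group, or whether every non-hyperfinite countable Borel equivalence relation lies above a successor.

The proof starts from the fact that a set of small measure in a Bernoulli shift is close to being amenable. For trees this comes from entropy inequalities (see Backhausz and Szegedy \cite{BS} and Cs\'oka, Mester and Pete \cite{CMP}), and for exact groups it was proved by Fr\k{a}czyk \cite{Fra}. It is related to the solid ergodicity theorem of Chifan and Ioana \cite{CI}. In Section \ref{s:small} we prove the pointwise form of it that we need. In Section \ref{s:null} we pass from small sets to null sets, which is the main new step. Every null set is contained in the upper limit of a sequence of sets taken from one fixed countable algebra, and the measures of these sets may be made to decrease as quickly as we please. So it is enough to discard countably many exceptional null sets in advance, after which all the remaining null sets can be shown to be hyperfinite. The colorings used for this are those of Borel asymptotic dimension, introduced by Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST}. Our construction of them is close in spirit to the work of Naryshkin and Vaccaro \cite{NV1}, \cite{NV2}. Section \ref{s:proof} contains the proofs of the results stated above.

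\section{The small sets of a Bernoulli shift}\label{s:small}

In this section we construct almost equivariant probability measures over sets of small measure. The group $\Gamma$ may be any countable group.

We fix some notation. $P(\Gamma)$ is the space of probability measures on $\Gamma$, with the $\ell^1$-norm and the action of $\Gamma$ by left translation. For a Borel map $x \mapsto p_x$ from $X$ to $P(\Gamma)$ and $s \in \Gamma$, let
\[ e_s^p(x) = \| p_{s \cdot x} - s \cdot p_x \|_1. \]
This quantity is at most $2$ and is convex in $p$.

\begin{theorem}\label{reiter}
Let $\Gamma \actson (X, \mu)$ be a Bernoulli shift. For every finite $S \subset \Gamma$ and $\theta > 0$ there is $\varepsilon = \varepsilon(S, \theta) > 0$ with the following property. If $C \subset X$ is Borel and $\mu(C) < \varepsilon$, then there is a Borel map $p \colon X \to P(\Gamma)$ such that
\[ e_s^p(x) \leq \theta \quad \hbox{for all } s \in S \hbox{ and almost every } x \in C \cap s^{-1} C. \]
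\end{theorem}

This statement passes to factors: pull $C$ back and take the conditional expectation of $p$. So for the rest of the section we may assume that
\[ X = \{-1, 1\}^I, \qquad I = \Gamma \times \N, \]
with the uniform product measure. We may also assume that $S$ is symmetric and contains the identity.

Call a function on $X$ {\it local} if it depends on finitely many coordinates. We attach to each local probability density $f$ a discrete analogue of F\"ollmer's drift \cite{Fol}. Let $\omega \in [0,1]^I$ have distinct coordinates, and order $I$ by the values $\omega_i$. Let $\mcF_i$ be the $\sigma$-algebra generated by the $x_j$ with $\omega_j < \omega_i$, and put
\[ a_i^f(x, \omega) = \frac{\EE(x_i f \mid \mcF_i)}{\EE(f \mid \mcF_i)}, \]
where $0/0 = 0$. This is the conditional mean of $x_i$ under $f\mu$, given the earlier coordinates. Suppose that $f$ depends only on the coordinates in the finite set $J$. Then $a_i^f = 0$ for $i \notin J$, while for $i \in J$ the function $a_i^f$ depends only on the earlier coordinates in $J$. Moreover,
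\begin{equation}\label{product}
f = \prod_{i \in J} (1 + a_i^f x_i).
\end{equation}
We regard $a^f(x, \omega)$ as a vector in $\ell^2(I)$.

\begin{lemma}\label{drift}
Let $f$ and $g$ be local probability densities. For each $\omega$, the following hold:
\begin{enumerate}
\item \label{d:close} if $g \leq c f$, then $\int \|a^g - a^f\|^2 \, g \ud \mu \leq 2 \log c$;
\item \label{d:large} for every $T > 0$,
\[ \int_{\{\|a^f\|^2 \leq T\}} f \ud \mu \leq \big( e^T \mu(\{f > 0\}) \big)^{1/2}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{d:close} The relative entropy of $g\mu$ with respect to $f\mu$ is at most $\log c$. By the chain rule, it equals the $g\mu$-expectation of the sum over $i$ of the relative entropies of the conditional laws of $x_i$. These are laws on $\{-1, 1\}$ with means $a_i^g$ and $a_i^f$. By Pinsker's inequality, the $i$-th term is at least $\frac12 (a_i^g - a_i^f)^2$.

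\eqref{d:large} Let $b_i = a_i^f$ if $\sum_{\omega_j \leq \omega_i} (a_j^f)^2 \leq T$, and let $b_i = 0$ otherwise. Then $b_i$ is $\mcF_i$-measurable and $\sum_i b_i^2 \leq T$. Put $f' = \prod_i (1 + b_i x_i)$. Integrating out one coordinate at a time, from the last to the first, gives
\[ \int \prod_{i} \frac{(1 + b_i x_i)^2}{1 + b_i^2} \ud \mu = 1. \]
Hence $\int (f')^2 \ud \mu \leq e^T$. By \eqref{product}, $f' = f$ wherever $\|a^f\|^2 \leq T$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We first prove Theorem \ref{reiter} on average, with respect to arbitrary weights.

\begin{lemma}\label{weighted}
For every $\eta > 0$ there is $\varepsilon > 0$ such that the following holds. Suppose that $\mu(C) < \varepsilon$ and that $w_s \geq 0$, for $s \in S$, are functions supported in $C \cap s^{-1}C$ with $\sum_s \int w_s \ud \mu = 1$. Then there is a Borel map $p \colon X \to P(\Gamma)$ with
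\[ \sum_{s \in S} \int e_s^p \, w_s \ud \mu < \eta. \]
\end{lemma}

\begin{proof}
Choose $T$, and then $\varepsilon$, so that
\begin{equation}\label{choice}
4 \Big( \frac{8 \log (2|S|)}{T} \Big)^{1/2} + 4 (e^T \varepsilon)^{1/2} < \frac{\eta}{2}.
\end{equation}
We may approximate $C$ by a clopen set $C'$ of measure less than $\varepsilon$, and approximate the $w_s$ in $L^1$ by local weights supported in $C' \cap s^{-1} C'$. Since $e_s^p \leq 2$, it is enough to obtain the bound $\eta/2$ when the $w_s$ are local.

For a local density $f$, define $p^f \colon X \to P(\Gamma)$ by
\[ p_x^f(\gamma) = \int_{[0,1]^I} \ \sum_{n \in \N} \frac{a^f_{(\gamma, n)}(x, \omega)^2}{\|a^f(x, \omega)\|^2} \ud \omega. \]
When $a^f(x, \omega) = 0$, the integrand is understood to be the point mass at the identity. Let $f_s(x) = f(s \cdot x)$. Since the law of $\omega$ is invariant, translation by $s$ carries the drift of $f_s$ at $x$ to the drift of $f$ at $s \cdot x$. For nonzero $a, a' \in \ell^2(I)$, the probability vectors $a^2/\|a\|^2$ and $(a')^2/\|a'\|^2$ are at $\ell^1$-distance at most $4\|a - a'\|/\|a\|$. Therefore
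\begin{equation}\label{pointwise}
e_s^{p^f}(x) \leq \int \Big( \frac{4}{\sqrt{T}} \, \|a^f - a^{f_s}\| + 2 \cdot 1_{\{\|a^f\|^2 \leq T\}} \Big) \ud \omega.
\end{equation}
Here the integrand is at least $2$ whenever one of the two drifts vanishes, so the convention above does no harm.

We apply this to the density
\[ f(x) = \frac12 \sum_{s \in S} \big( w_s(x) + w_s(s^{-1} \cdot x) \big), \]
which is supported in $C$. We have $\sum_s w_s \leq 2f$ and $w_s \leq 2 f_s$. Let $m_s = \int w_s \ud \mu$. When $m_s > 0$, Lemma \ref{drift} \eqref{d:close} compares the density $w_s/m_s$ both with $f$ and with $f_s$, with $c = 2/m_s$. This gives
\[ \sum_{s \in S} \int \|a^f - a^{f_s}\|^2 \, w_s \ud \mu \leq 8 \sum_{s \in S} m_s \log \frac{2}{m_s} \leq 8 \log (2|S|). \]
Now multiply \eqref{pointwise} by $w_s$, integrate, and sum over $s$. Estimate the first term by the Cauchy--Schwarz inequality and the second by Lemma \ref{drift} \eqref{d:large}. The result is at most the left side of \eqref{choice}.
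\end{proof}

\begin{proof}[Proof of Theorem \ref{reiter}]
Let $\varepsilon$ be given by Lemma \ref{weighted} for $\eta = \theta/4$, and let $\mu(C) < \varepsilon$. Let $\Omega$ be the disjoint union of the measure spaces $C \cap s^{-1}C$ for $s \in S$. We view $e^p = (e_s^p)_{s \in S}$ as a function on $\Omega$. The set
\[ \mcK = \{ \varphi \in L^2(\Omega) \mid \varphi \geq e^p \hbox{ for some Borel } p \colon X \to P(\Gamma) \} \]
is convex. Its closure contains the constant $\theta/4$. Otherwise there would be a nonzero $w \in L^2(\Omega)$ with $\int \varphi w > (\theta/4) \int w$ for all $\varphi \in \mcK$. As $\mcK$ is closed upwards, $w$ would be nonnegative, contrary to Lemma \ref{weighted}.

Fix an integer $q \geq 4/\theta$. By the previous paragraph, for each $n \geq 0$ there is a map $p^n$ such that the set
\[ B_n = \{ x \mid x \in C \cap s^{-1}C \hbox{ and } e_s^{p^n}(x) > \theta/2 \hbox{ for some } s \in S \} \]
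satisfies $\mu(S^{(n+1)q} B_n) \leq 2^{-n}$. We patch these maps together. Let $d_S$ be the path metric of the graph with edges $(x, s \cdot x)$, $s \in S$, and put
\[ h(x) = \sup_{n} \, \max \Big( 0, \ n + 1 - \frac{d_S(x, B_n)}{q} \Big). \]
By the Borel--Cantelli lemma, $h$ is finite almost everywhere. It is $1/q$-Lipschitz for $d_S$, and $x \notin B_n$ whenever $n \geq \lfloor h(x) \rfloor$. Define $p^t$ for real $t \geq 0$ by linear interpolation, and let $p_x = p_x^{h(x)}$. For almost every $x \in C \cap s^{-1}C$,
\[ e_s^p(x) \leq \big\| p_{s \cdot x}^{h(s \cdot x)} - p_{s \cdot x}^{h(x)} \big\|_1 + \big\| p_{s \cdot x}^{h(x)} - s \cdot p_x^{h(x)} \big\|_1 \leq \frac{2}{q} + \frac{\theta}{2} \leq \theta. \qedhere \]
\end{proof}

We will use these maps in the following form. Restrict to the free part of $X$, and let $F \subset E_\Gamma$ be a Borel subequivalence relation. Enumerate $\Gamma = \{\gamma_n\}_{n \in \N}$. Push $p_x$ forward to the orbit of $x$ by the map $\gamma \mapsto \gamma^{-1} \cdot x$. Then push it to the class $[x]_F$ by sending $z$ to the first point $\gamma_n \cdot z$ which lies in $[x]_F$. The second map depends only on the class of $x$. So the resulting probability measures $\bar p_x$ on $[x]_F$ satisfy
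\begin{equation}\label{push}
\| \bar p_{s \cdot x} - \bar p_x \|_1 \leq e_s^p(x) \quad \hbox{whenever } (s \cdot x, x) \in F.
\end{equation}

\section{The null sets of a hyperbolic graph}\label{s:null}

Our goal here is to show that, inside a suitable conull set, all null sets are hyperfinite.

Throughout the section, $G$ is a Borel graph with degrees at most $\Delta$ whose connected components are all $\delta$-hyperbolic, for fixed finite $\Delta$ and $\delta$. We call such a graph {\it hyperbolic}. Its path metric is $d$ and its connectedness relation is $E_G$. We write $B_r(x)$ for the closed ball of radius $r$ and $B_r(D)$ for the closed $r$-neighborhood of a set $D$. The {\it $\rho$-components} of a set are the components of the graph on that set in which points at distance at most $\rho$ are joined. We use that a Borel graph of bounded degree has a proper Borel coloring with finitely many colors, and hence a maximal independent set which is Borel \cite{KST}. For the basic facts of hyperbolic geometry we refer to \cite{GH}.

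\begin{theorem}\label{null}
Let $\Gamma$ be a countably infinite group, let $(X, \mu)$ be the free part of a Bernoulli shift of $\Gamma$, and let $S \subset \Gamma$ be finite. Suppose that $G$ is a hyperbolic Borel graph on $X$ all of whose edges have the form $(x, s \cdot x)$ with $s \in S$. Then there is a $\Gamma$-invariant conull Borel set $X_0 \subset X$ such that $E_G | N$ is hyperfinite for every null Borel set $N \subset X_0$.
\end{theorem}

The proof needs two lemmas, neither of which involves a measure on $X$. The first is a Borel version of a theorem of Chv\'atal and Lov\'asz \cite{CL}.

\begin{lemma}\label{kernel}
In a loopless Borel directed graph with bounded in-degrees and out-degrees, there is an independent Borel set $M$ which can be reached from every vertex by following at most two arrows.
\end{lemma}

\begin{proof}
Fix a proper Borel coloring with finitely many colors. Go through the colors in increasing order, and put a vertex into $M_1$ if it has no arrow to a vertex already in $M_1$. Then every vertex is in $M_1$ or has an arrow into $M_1$, and every arrow inside $M_1$ increases the color. Now go through the colors in decreasing order, and put a vertex of $M_1$ into $M$ if it has no arrow to a vertex already in $M$. The set $M$ is independent, and every vertex of $M_1 \setminus M$ has an arrow into $M$.
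\end{proof}

The point of the second lemma is that the number of colors does not depend on the scale.

\begin{lemma}\label{colors}
There is $k = k(\delta, \Delta)$ such that for every integer $\rho \geq 1$ there are integers $L = L(\rho)$ and $r = r(\rho)$ with the following property. Let $D$ be a Borel set of vertices. Suppose that each $y \in B_L(D)$ is assigned, in a Borel way, a probability measure $\bar p_y$ on its component, and that
\[ \| \bar p_x - \bar p_y \|_1 \leq \frac{1}{100} \quad \hbox{for all } x \in D \hbox{ and } y \in B_L(x). \]
Then $D$ is a union of $k$ Borel sets whose $\rho$-components have diameter at most $r$.
\end{lemma}

\begin{proof}
The letter $c$ stands for constants, not always the same, which depend only on $\delta$ and $\Delta$. Let $\lambda$ be an integer which is large compared with $\delta + 1$; it is fixed in Claim \ref{central}. Given an integer $R \geq 1$, let $\ell \geq R$ be an integer which is large in terms of $R$, $\delta$ and $\Delta$, and put
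\[ L = R + (4\lambda + 1)\ell. \]
We will define a Borel map $m$ on $B_R(D)$ such that
\begin{equation}\label{goal}
d(x, m(x)) \leq L \ \hbox{ for } x \in B_R(D), \qquad |m(B_R(x_0))| \leq k \ \hbox{ for } x_0 \in D,
\end{equation}
where $k$ does not depend on $R$.

Call $y \in B_L(D)$ {\it central} if there is no $v \in B_\lambda(y)$ with
\[ \sum_z \big( d(y, z) - d(v, z) \big) \, \bar p_y(z) \geq \lambda/4. \]
Let $Z$ be the set of central points. For $y \in B_L(D) \setminus Z$, let $f(y)$ be the first such $v$ in some Borel linear order. Let $M'$ be a Borel subset of $Z$ which is maximal among those whose points are at distance more than $\ell$ from one another. Let $M$ be given by Lemma \ref{kernel} for the directed graph with an arrow from $y$ to $f^t(y)$ whenever $1 \leq t \leq \ell$ and $f^t(y)$ is defined and different from $y$.

Let $x \in B_R(D)$. If $f^t(x) \in Z$ for some $t \leq 4\ell$, call $x$ {\it short}, and let $m(x)$ be the first point of $M'$ within distance $\ell$ of $f^t(x)$. Otherwise call $x$ {\it long}. In this case $f^t(x)$ is defined for all $t \leq 4\ell$. Since $M$ is reached from $f^{2\ell}(x)$ by at most two arrows, there is a least $t \in [2\ell, 4\ell]$ with $f^t(x) \in M$, and we let $m(x) = f^t(x)$. In both cases $d(x, m(x)) \leq L - R$.

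Now fix $x_0 \in D$, and define a $1$-Lipschitz function on its component by
\[ \varphi(u) = \sum_z \big( d(u, z) - d(x_0, z) \big) \, \bar p_{x_0}(z). \]
For $y \in B_L(x_0)$ and $v \in B_\lambda(y)$, the sum in the definition of a central point differs from $\varphi(y) - \varphi(v)$ by at most $\lambda/100$. So for $y \in B_L(x_0)$,
\begin{align}
\varphi(f(y)) &\leq \varphi(y) - \lambda/5 && \hbox{if } y \notin Z, \label{descent} \\
\varphi(v) &> \varphi(y) - 0.26\,\lambda && \hbox{if } y \in Z \hbox{ and } v \in B_\lambda(y). \label{flat}
\end{align}

\begin{claim}\label{central}
The map $m$ takes at most $c$ values on the short points of $B_R(x_0)$.
\end{claim}

\begin{proof}
Suppose that $a_1, a_2, a_3 \in Z \cap B_L(x_0)$ and that all three Gromov products $(a_{i+1} | a_{i+2})_{a_i}$ are at least $2\lambda$, with indices taken modulo $3$. Let $b_i$ be the vertex at distance $\lambda$ from $a_i$ on a geodesic to $a_{i+1}$. For every vertex $z$ in the component,
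\[ \sum_{i=1}^3 \big( d(b_i, z) - d(a_i, z) \big) \leq -\lambda + O(\delta), \]
with an absolute implied constant. In a tree this holds because at least two of the three moves from $a_i$ to $b_i$ go straight towards $z$. The general case follows by approximating the seven points by a tree. Averaging over $z$, we find an $i$ with $\varphi(b_i) \leq \varphi(a_i) - \lambda/3 + O(\delta)$. We fix $\lambda$ so large that this contradicts \eqref{flat}.

Thus every triple in $Z \cap B_L(x_0)$ has a Gromov product less than $2\lambda$. We may assume that this set is nonempty. Choose $a$ and $b$ in it at maximal distance, and let $u$ be any point of it. If $(a|b)_u < 2\lambda$, then $u$ is within $c$ of a geodesic $[a, b]$. If $(b|u)_a < 2\lambda$, then $d(a, u) < 4\lambda$, because $d(b, u) \leq d(a, b)$. The remaining case is symmetric. Hence $Z \cap B_L(x_0)$ lies within $c$ of a geodesic of length at most $2L$. For $\ell$ large, it therefore contains at most $4L/\ell + 1 \leq 16\lambda + 9$ points of $M'$. All the values in question are among these points.
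\end{proof}

\begin{claim}\label{long}
The map $m$ takes at most $c$ values on the long points of $B_R(x_0)$.
\end{claim}

\begin{proof}
We first show that the set
\[ Q = \{ f^t(x) \mid x \in B_R(x_0) \hbox{ is long and } \ell \leq t \leq 4\ell \} \]
has at most $c\ell$ elements. If $x \in B_R(x_0)$ is long and $t \leq t' \leq 4\ell$, then by \eqref{descent},
\[ \frac{\lambda}{5}(t' - t) \leq \varphi(f^t(x)) - \varphi(f^{t'}(x)) \leq d(f^t(x), f^{t'}(x)) \leq \lambda (t' - t). \]
So $t \mapsto f^t(x)$ is an injective quasi-geodesic, with constants depending only on $\lambda$. Let $u = f^t(x) \in Q$. By the Morse lemma, each vertex $v$ on a geodesic $[x, u]$ is within $c$ of the part of this path from $x$ to $u$. Hence
\begin{equation}\label{slope}
\varphi(v) \geq \varphi(u) + d(v, u)/5 - c \quad \hbox{for } v \in [x, u].
\end{equation}

Let $u' = f^{t'}(x')$ be another point of $Q$, with $|\varphi(u) - \varphi(u')| \leq 1$. Let $y$ be a vertex nearest the middle of a geodesic $[u, u']$. By hyperbolicity, $d(y, z) \leq \frac12 (d(u, z) + d(u', z)) + c$ for all $z$, and so
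\begin{equation}\label{convex}
\varphi(y) \leq \varphi(u) + c.
\end{equation}
Since quadrilaterals are thin, $y$ is within $c$ of $[x, x']$, $[x, u]$ or $[x', u']$. On $[x, x']$ we have $\varphi \geq \varphi(x) - 2R \geq \varphi(u) + \lambda\ell/5 - 2R$, so \eqref{convex} rules out the first possibility when $\ell$ is large. In the other two cases, \eqref{slope} and \eqref{convex} give $d(y, u) \leq c$ or $d(y, u') \leq c$. Either way, $d(u, u') \leq c$.

Because the degrees are bounded, each interval of length $1$ contains $\varphi(u)$ for at most $c$ points $u \in Q$. As $|\varphi| \leq L \leq (4\lambda + 2)\ell$ on $Q$, we conclude that $|Q| \leq c\ell$.

For each value of $m$ on the long points of $B_R(x_0)$, write it as $m(x) = f^t(x)$ and consider the $\ell + 1$ points $f^{t - \ell}(x), \dots, f^t(x)$ of $Q$. These sets are disjoint for different values. Indeed, if two of them met, then one value would be carried to the other by at most $\ell$ applications of $f$, whereas $M$ is independent. So there are at most $|Q|/\ell \leq c$ values.
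\end{proof}

The two claims give \eqref{goal}, with $k$ depending only on $\delta$ and $\Delta$. Now take $R = k\rho$. For $0 \leq j < k$, let
\[ D^j = \{ x \in D \mid m(B_{j\rho}(x)) = m(B_{(j+1)\rho}(x)) \}. \]
These sets cover $D$, since for $x \in D$ the $k + 1$ sets $m(B_{j\rho}(x))$, $0 \leq j \leq k$, are increasing, nonempty and of size at most $k$. If $x, y \in D^j$ and $d(x, y) \leq \rho$, then
\[ m(B_{j\rho}(x)) \subset m(B_{(j+1)\rho}(y)) = m(B_{j\rho}(y)), \]
and by symmetry equality holds. So the set $m(B_{j\rho}(x))$ is constant on each $\rho$-component of $D^j$. It lies within $R + L$ of $x$, and we may take $r = 2(R + L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
We may assume that $S$ is symmetric and contains the identity. Let $k$, $L(\cdot)$ and $r(\cdot)$ be given by Lemma \ref{colors}. Put $d_0 = 0$, and for $i \geq 1$ let
\[ \rho_i = 2 d_{i-1} + i, \qquad d_i = r(\rho_i) + \rho_i + 2 d_{i-1}. \]
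Let $S_i = S^{L(\rho_i)}$, and let $\varepsilon_i = \varepsilon(S_i, 1/100)/|S_i|$ in the notation of Theorem \ref{reiter}.

We begin by defining $X_0$. Fix a countable algebra $\mcA$ of sets which generates the Borel $\sigma$-algebra of $X$. For each $i$ and each $D \in \mcA$ with $\mu(D) < \varepsilon_i$, apply Theorem \ref{reiter} to $C = S_i D$, with the finite set $S_i$ and $\theta = 1/100$. Each of these countably many applications has an exceptional null set. Let $X_0$ be a $\Gamma$-invariant conull Borel set which avoids all of them. Using \eqref{push} with $F = E_G$, we may apply Lemma \ref{colors} to $G|X_0$ and $D \cap X_0$. This yields the following:
\begin{itemize}
\item[($*$)] if $D \in \mcA$ and $\mu(D) < \varepsilon_i$, then $D \cap X_0$ is a union of $k$ Borel sets whose $\rho_i$-components have diameter at most $r(\rho_i)$.
\end{itemize}

Now let $N \subset X_0$ be a null Borel set. For each $n$, cover $N$ by countably many members of $\mcA$ whose measures sum to less than $2^{-n}$. Listing all of these together gives a sequence $A_n \in \mcA$ with $\sum_n \mu(A_n) < \infty$, such that every point of $N$ lies in $A_n$ for infinitely many $n$. Choose $n_1 < n_2 < \cdots$ with $\sum_{n \geq n_i} \mu(A_n) < \varepsilon_i$, and let
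\[ D_i = \bigcup_{n_i \leq n < n_{i+1}} A_n. \]
Then $D_i \in \mcA$, $\mu(D_i) < \varepsilon_i$, and every point of $N$ lies in infinitely many $D_i$. Write $D_i \cap X_0 = \bigcup_{j < k} D_i^j$ as in ($*$). Since $k$ does not depend on $i$,
\[ N \subset \bigcup_{j < k} N^j, \qquad \hbox{where } N^j = \limsup_i D_i^j. \]
It is enough to show that $E_G$ is hyperfinite on the $E_G$-saturation of each $N^j$.

Fix $j$. Call the $\rho_i/4$-neighborhood of a $\rho_i$-component of $D_i^j$ an {\it $i$-piece}. Distinct $i$-pieces are at distance more than $\rho_i/2 > d_{i-1}$. Let $F_0$ be equality on $X_0$. Let $F_i$ be the smallest equivalence relation which contains $F_{i-1}$ and has each $i$-piece inside a single class. These relations are Borel, increasing and contained in $E_G$.

By induction, the classes of $F_i$ have diameter at most $d_i$. Indeed, an $F_{i-1}$-class meets at most one $i$-piece. So an $F_i$-class is either an $F_{i-1}$-class or the union of the $F_{i-1}$-classes which meet a given $i$-piece. In particular, the classes of $F_i$ are finite.

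If $x \in N^j$, then $B_{\rho_i/4}(x) \subset [x]_{F_i}$ for infinitely many $i$. As $\rho_i \to \infty$, the union of the classes $[x]_{F_i}$ is the whole component of $x$. Thus $E_G = \bigcup_i F_i$ on the saturation of $N^j$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We use the following standard facts (see \cite{DJK}, \cite{JKL}, \cite{KM}). A countable Borel equivalence relation is {\it $\nu$-hyperfinite} if it is hyperfinite on a $\nu$-conull Borel set. A free action of a non-amenable group which preserves a probability measure $\nu$ is not $\nu$-hyperfinite. An increasing union of $\nu$-hyperfinite relations is $\nu$-hyperfinite. If $f$ is a Borel reduction of $F$ to $E$ and both relations are countable, then the saturation $A$ of the image of $f$ is Borel and $F \sim_B E|A$. We write $\oplus$ for disjoint unions.

\begin{lemma}\label{successor}
Let $E$ be a countable Borel equivalence relation on $X$ with an ergodic invariant probability measure $\mu$. Suppose that $E$ is not $\mu$-hyperfinite, but that $E|N$ is hyperfinite for every null Borel set $N$. Then the following hold:
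\begin{enumerate}
\item \label{s:absorb} $E \oplus E_0 \leq_B E|A$ for every invariant conull Borel set $A$;
\item \label{s:succ} $E$ is a successor of $E_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{s:absorb} The relation $E|A$ is not hyperfinite, so $E_0 \oplus E_0 \leq_B E_0 \leq_B E|A$ by \cite{HKL}. The images of the two copies of $E_0$ have disjoint saturations. By ergodicity one of these, say $N'$, is null. The set $N = N' \cup (X \setminus A)$ is null and invariant, and so
\[ (E|N) \oplus E_0 \leq_B E_0 \leq_B E|N'. \]
Combine this reduction with the identity map on $A \setminus N'$.

\eqref{s:succ} We have $E \not\leq_B E_0$, since $E$ is not hyperfinite. Let $f \colon Y \to X$ be a Borel reduction of a Borel equivalence relation $F$ to $E$. The saturation of $f(Y)$ is analytic and invariant, so it is null or conull. If it is null, then it lies in a null Borel set $N$, and $F \leq_B E|N \leq_B E_0$. Suppose that it is conull. The Jankov--von Neumann theorem gives a $\mu$-measurable map $g$ into $Y$ with $f(g(x)) \, E \, x$ for almost every $x$. There is an invariant conull Borel set $A$ on which this holds and $g$ is Borel. Then $g$ reduces $E|A$ to $F$, and $E \leq_B F$ by \eqref{s:absorb}.
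\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be a finite symmetric generating set of $\Gamma$. Let $G$ be the graph with edges $(x, s \cdot x)$, $s \in S$, on the free part of $X$. Its components are copies of a Cayley graph of $\Gamma$, so it is hyperbolic. Let $X_0$ be given by Theorem \ref{null}. Then $E$ is hyperfinite on every null Borel set. If it were hyperfinite on a set of positive measure, then it would be hyperfinite on the saturation of that set, which is conull. This is impossible, as $\Gamma$ is not amenable. So \eqref{m:null} holds, and \eqref{m:succ} follows from Lemma \ref{successor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{many}]
Let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is hyperbolic and residually finite, and has property (T). For $0 < t \leq 1/2$, let $E^t$ be the successor obtained from the Bernoulli shift with base measure $(t, 1-t)$.

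Suppose that $f$ is a Borel reduction of $E^t$ to $E^{t'}$. Since $f$ is countable-to-one, it is injective on some Borel set $A$ of positive measure. It is then an isomorphism of $E^t|A$ with $E^{t'}|f(A)$. By Theorem \ref{main} \eqref{m:null}, this isomorphism preserves null sets in both directions. Equivalent invariant measures of an ergodic relation are proportional, so the two Bernoulli shifts are stably orbit equivalent.

By Popa's superrigidity theorem \cite{Pop}, stably orbit equivalent Bernoulli shifts of a torsion-free property (T) group are conjugate up to an automorphism of the group. Composing a Bernoulli shift with an automorphism does not change its conjugacy class. By Bowen's theorem \cite{Bow}, conjugate Bernoulli shifts of a residually finite group over finite bases have the same base entropy. Hence $t = t'$.

For the second statement, let $\{R_n\}_{n \in \N}$ be any sequence of relations given by Theorem \ref{main}. For nonempty $J \subset \N$, put $R_J = \bigoplus_{n \in J} R_n$. Suppose that $F \leq_B R_\N$, and let $J$ be the set of $n$ such that the saturation of the image is conull in the $n$-th summand. If $J$ is empty, then $F \leq_B E_0$. Otherwise the proof of Lemma \ref{successor}, applied in each summand, gives
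\[ R_J \leq_B F \leq_B R_J \oplus E_0 \leq_B R_J. \]

Next, suppose that $R_J \leq_B R_{J'}$. For $n \in J$, ergodicity shows that a conull part of the $n$-th summand is mapped into a single summand, say the $\iota(n)$-th. Its image is not hyperfinite, and so has conull saturation. It follows that $\iota \colon J \to J'$ is injective and that $R_n \sim_B R_{\iota(n)}$. Conversely, any such injection gives a reduction of $R_J$ to $R_{J'}$.

Therefore $[E_0, R_\N]$ is isomorphic to $\omega + 1$ when the $R_n$ are all equal, and to the power set of $\N$ when they are pairwise incomparable.
\end{proof}

For arbitrary groups we also need the theorem of Connes, Feldman and Weiss \cite{CFW}, in the following form (see \cite{JKL}). Let $\nu$ be a quasi-invariant probability measure for a countable Borel equivalence relation $F$. Suppose that there are Borel assignments of probability measures $\bar p^{\,n}_x$ on $[x]_F$ such that $\|\bar p^{\,n}_x - \bar p^{\,n}_y\|_1 \to 0$ for $\nu$-almost every $x$ and all $y \in [x]_F$. Then $F$ is $\nu$-hyperfinite.

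\begin{proof}[Proof of Theorem \ref{general}]
Fix finite sets $S_1 \subset S_2 \subset \cdots$ with union $\Gamma$.

\eqref{g:borel} Let $(X, \mu)$ be the free part of $[0,1]^\Gamma$. By the theorem of Gaboriau and Lyons \cite{GL}, after discarding an invariant null set, $E_\Gamma$ contains the orbits of a free measure preserving action of $\F_2$. The standard generators of $\F_2$ define an acyclic $4$-regular Borel graph. Let $G_n$ consist of those of its edges which have the form $\{x, s \cdot x\}$ with $s \in S_n$. The relations $E_{G_n}$ increase to $E_{\F_2}$, so for some $n$ the graph $G = G_n$ is not $\mu$-hyperfinite. Being acyclic, $G$ is hyperbolic. Let $X_0$ be given by Theorem \ref{null}.

Up to null sets, $X_0$ is a union of countably many $E_G$-invariant sets of positive measure on which $E_G$ is ergodic, together with an invariant set $W$ which contains no such set. For each $n$, we can partition $W$ into finitely many $E_G$-invariant sets of measure less than $\varepsilon(S_n, 1/n)$. Applying Theorem \ref{reiter} and \eqref{push} on each of them shows that $E_G|W$ is $\mu$-hyperfinite. So there is an $E_G$-invariant Borel set $A \subset X_0$ of positive measure such that $F = E_G|A$ is ergodic and not $\mu$-hyperfinite. By Lemma \ref{successor}, $F$ is a successor of $E_0$.

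It remains to induce an action of $\Gamma$ from $F$. On $\Gamma \times A$, let
\[ (\gamma, x) \sim (\gamma', x') \iff \gamma \cdot x = \gamma' \cdot x' \ \hbox{ and } \ x F x'. \]
Choosing in each class the pair whose first coordinate comes earliest in an enumeration of $\Gamma$ gives a Borel transversal. So the quotient $Y$ is a standard Borel space. The group $\Gamma$ acts on $Y$ by left multiplication in the first coordinate. This action is free, because $[\gamma, x] \mapsto \gamma \cdot x$ is an equivariant map to $X$. The map sending $x$ to $[1_\Gamma, x]$ reduces $F$ to the orbit equivalence relation on $Y$, and its image meets every orbit. Hence that relation is bireducible with $F$. It is therefore a successor of $E_0$, and it is treeable because $F$ is \cite{JKL}.

\eqref{g:measure} Let $(X, \mu)$ be the free part of the Bernoulli shift, and let $\mcA$ be a countable generating algebra. Apply Theorem \ref{reiter} with $S_n$ and $\theta = 1/n$, for each $n$, to every $C \in \mcA$ with $\mu(C) < \varepsilon(S_n, 1/n)$. Let $X_0$ be an invariant conull Borel set which avoids all the exceptional sets. Since $E = E_\Gamma|X_0$ is not $\mu$-hyperfinite, $E \not\leq_M E_0$.

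We claim that $E$ is $\nu$-hyperfinite for every probability measure $\nu$ on $X_0$ which is singular to $\mu$. Replacing $\nu$ by a convex combination of all its translates, we may assume that it is quasi-invariant. As $\mcA$ is dense in the measure algebra of $\mu + \nu$, there are $C_n \in \mcA$ with
\[ \mu(C_n) < \varepsilon(S_n, 1/n), \qquad \nu(C_n) > 1 - 2^{-n}. \]
For $\nu$-almost every $x$, each point in the orbit of $x$ lies in all but finitely many $C_n$. The maps which Theorem \ref{reiter} attaches to the $C_n$ have no exceptional points in $X_0$. So the claim follows from \eqref{push} and the theorem of Connes, Feldman and Weiss.

Now let $F$ be a countable Borel equivalence relation with $F \leq_M E$ and $F \not\leq_M E_0$. Choose a probability measure $\nu$ for which $F$ is not $\nu$-hyperfinite, and a Borel reduction $f$ to $E$ defined on a $\nu$-conull Borel set. Let $A$ be the saturation of the image of $f$, so that $E|A \leq_B F$. If $A$ were $\mu$-null, then the claim applied to $f_*\nu$ would make $F$ $\nu$-hyperfinite. So $A$ is conull.

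As in Lemma \ref{successor}, there is an invariant null Borel set $N' \subset A$ with $E_0 \leq_B E|N'$. Let $\nu'$ be any probability measure on $X_0$. By the claim, $E$ is hyperfinite on $N' \cup (X_0 \setminus A)$ after a $\nu'$-null set is removed. Reduce this part to $E|N'$, and use the identity on $A \setminus N'$. This reduces $E$, on a $\nu'$-conull set, to $E|A$ and hence to $F$. Thus $E \leq_M F$.
\end{proof}

\end{document}
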